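\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\Nus}{\mathrm{Nu}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\en}{\mathfrak e}
\newcommand{\fa}{\mathfrak a}

\title[Maximal heat transport under rotation]{Newtonian and micropolar convection under rotation. The exponent of maximal heat transport for large Prandtl numbers}
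\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{76F35, 76U05, 76A05, 35Q35, 47H11}
\keywords{Rayleigh--B\'enard problem, Nusselt number, rotating convection, micropolar fluid, Ekman layer, steady rolls}

\begin{document}

\begin{abstract}
We study three-dimensional Rayleigh--B\'enard convection of a Newtonian or micropolar fluid between flat no-slip plates, in a layer which may rotate about the vertical axis. We prove that all weak solutions satisfy $\Nus\le C(\Ra\log\Ra)^{1/3}$ with a constant independent of the rotation rate. The best exponent previously known to hold uniformly in the rotation was $2/5$. We then prove that the exponent $1/3$ is attained: for every large Rayleigh number there are a rotation rate and a smooth steady solution of the full equations with $\Nus\ge c\,\Ra^{1/3}(\log\Ra)^{-10}$. Hence the largest possible heat transport is $\Ra^{1/3+o(1)}$. Both results hold when the Prandtl number is infinite or at least proportional to the Rayleigh number.
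\end{abstract}

\maketitle

\section{Introduction and main results}

The basic quantitative question about a fluid layer heated from below is how much heat it can carry. The transport is measured by the Nusselt number $\Nus$, and the heating by the Rayleigh number $\Ra$. Malkus \cite{Malkus} predicted that $\Nus$ grows like $\Ra^{1/3}$. The motionless state has $\Nus=1$ for all $\Ra$, so it is natural to ask about the largest value of $\Nus$ among all solutions. To determine it one needs an upper bound, and also solutions which come close to that bound. Much is known about the first task and very little about the second. In this paper we carry out both, up to logarithms, for a layer between rigid plates which is allowed to rotate.

We work with the Boussinesq system for the micropolar fluid of Eringen \cite{Eringen}, in the dimensionless form used by Kalita and \L{}ukaszewicz \cite{KL}, written in a rotating frame:
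\begin{align}
&\frac1{\Pra}(u_t+u\cdot\nabla u)+\frac1E\,e_3\times u-(1+K)\Delta u+\nabla p=2K\rot\gamma+\Ra\,Te_3,\qquad \dv u=0,\label{eq:u}\\
&\frac M{\Pra}(\gamma_t+u\cdot\nabla\gamma)+\frac M{2E}\,e_3\times\gamma-L\Delta\gamma-G\nabla\dv\gamma+4K\gamma=2K\rot u,\label{eq:g}\\
&T_t+u\cdot\nabla T=\Delta T.\label{eq:T}
\end{align}
The velocity $u$, the microrotation $\gamma$, the temperature $T$ and the pressure $p$ are periodic in $x_1$ and $x_2$. With $z=x_3\in(0,1)$, the boundary conditions are
\begin{equation}\label{eq:bc}
u=\gamma=0\ \text{ for }z=0,1,\qquad T=1\ \text{ for }z=0,\qquad T=0\ \text{ for }z=1 .
\end{equation}
The Ekman number $E\in(0,\infty]$ is inversely proportional to the rotation rate. For $E=\infty$ this is the problem of \cite{KL}. For $K=0$ the microrotation decouples, and \eqref{eq:u}, \eqref{eq:T} describe a Newtonian fluid.

We fix $K,M,G\ge0$ and $L,L_*,c_0>0$, and we assume that
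\begin{itemize}
\item[(H)] $c_0\Ra\le\Pra\le\infty$, and the horizontal periods do not exceed $L_*$.
\end{itemize}
A condition of this form on the Prandtl number gives the regular global attractor in \cite{KL}. Here $c_0$ need not be large and no relation between $K$ and $L$ is required. The words ``for large $\Ra$'' always refer to a threshold which depends only on the six fixed constants. We write
$$
R=\frac{\Ra}{1+K},\qquad \Lambda=\log R .
$$

\begin{theorem}\label{thm:upper}
There is a universal constant $C$ with the following property. Assume {\rm(H)} and let $\Ra$ be large. Then, for every $E\in(0,\infty]$, every weak solution of \eqref{eq:u}--\eqref{eq:bc} in the sense of Definition \ref{def:weak} satisfies
$$
\Nus\le C\,(R\log R)^{1/3}.
$$
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $\Ra$ be large and $c_0\Ra\le\Pra\le\infty$. There are an Ekman number with
$$
R^{-2/3}\Lambda^{-6}\le(1+K)E\le3R^{-2/3}
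$$
and a smooth steady solution of \eqref{eq:u}--\eqref{eq:bc} such that
$$
\Nus\ge\tfrac15\,R^{1/3}(\log R)^{-10}.
$$
This solution does not depend on $x_2$ and has period $2\pi((1+K)E/10)^{1/3}$ in $x_1$.
\end{theorem}

\begin{corollary}
For $\Pra\ge c_0\Ra$, let $\Nus_{\max}$ be the supremum of $\Nus$ over all rotation rates, all periods at most $L_*$ and all weak solutions. Then
$$
\lim_{\Ra\to\infty}\frac{\log\Nus_{\max}}{\log\Ra}=\frac13,
$$
uniformly in $\Pra$, for the Newtonian fluid and for every micropolar one.
\end{corollary}

Let us compare these statements with earlier work, starting with upper bounds. Without rotation and for $\Pra=\infty$, Constantin and Doering \cite{CD} obtained the exponent $1/3$ with a logarithmic correction. The correction was reduced in \cite{DOR,OS}, and a bound without it is given in \cite{CM}. Finite Prandtl numbers are treated in \cite{Wang,CNO}, and micropolar fluids in \cite{KLL,CKLM}. With rotation the problem changes, because Ekman layers pump fluid away from the plates. For $\Pra=\infty$ the exponent $1/3$ was known when the rotation is slow enough \cite{CHP}, and further bounds which depend on $E$ can be found in \cite{Yan,Tilgner}. As far as we know, the best bound valid for all rotation rates was the estimate $\Nus\le C\Ra^{2/5}$ of Doering and Constantin \cite{DC}. Theorem \ref{thm:upper} lowers this exponent to $1/3$, and by Theorem \ref{thm:lower} it cannot be lowered further.

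In the other direction, we know of no earlier proof that the Nusselt numbers of solutions between flat no-slip plates are unbounded, with or without rotation. Steady non-rotating rolls have been studied by matched asymptotics and numerically, see \cite{CC,Wen1} for stress-free plates and \cite{Wen2} for no-slip ones. F\"oldes and Park \cite{FP} recently proved a lower bound with exponent $7/192$ for a stochastically forced planar problem with stress-free plates. For rapid rotation, asymptotically reduced equations have solutions with a single horizontal wavenumber. These were found by Bassom and Zhang \cite{BZ}, their heat transport was estimated from below by Grooms \cite{Grooms}, and Ekman pumping was added to the model by Julien et al.\ \cite{Julien}. They are the closest predecessors of Theorem \ref{thm:lower} and they guide our construction. The relation $\Ra\approx E^{-3/2}$ in that theorem is the one proposed in \cite{KSA} for the end of the rotation-dominated regime.

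The proof of Theorem \ref{thm:upper} starts from two known ideas. One is to weight the heat flux by the inverse distance to the plates \cite{DOR}. The other is to estimate the flux near a plate by the maximum principle \cite{CD,OS}. The new observation is that the weighted flux is coercive under rapid rotation if the plates are made stress-free. Restoring the no-slip condition changes the vertical velocity by an amount proportional to the thickness of the Ekman layer, and the maximum principle controls this change.

For Theorem \ref{thm:lower} we do not perturb a solution of the reduced equations. Its boundary layers are expected to be unstable to many short waves, so the linearized operator would be hard to invert. We use degree theory instead, follow only the first horizontal harmonic, and allow the other harmonics to be as large as the weighted energy estimate permits. Whatever they are, the first harmonic approximately solves a Sturm--Liouville problem whose potential is the mean temperature gradient. This keeps it positive along a homotopy, and its positivity in turn bounds the temperature drop needed to sustain a given heat flux.

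The lower bound uses the rotation in an essential way. We do not settle whether the exponent $1/3$ is attained for $E=\infty$, and we make no claim about the stability of the rolls.

The paper is arranged as follows. Section \ref{sec:stokes} contains the linear estimates used in both proofs. Section \ref{sec:form} defines weak solutions and the Nusselt number, and Section \ref{sec:upper} proves Theorem \ref{thm:upper}. In Section \ref{sec:apriori} we derive a priori estimates for steady rolls, and in Section \ref{sec:exist} we use them to prove Theorem \ref{thm:lower}.

\section{Weighted estimates for the rotating Stokes problem}\label{sec:stokes}

We denote the horizontal mean by $\av{\cdot}$ and put $\|f\|^2=\int_0^1\av{|f|^2}\,dz$. Integrals without limits are taken over $z\in(0,1)$. In this section $A\lesssim A'$ means $A\le CA'$ with a universal constant $C$.

For $\delta\in(0,\infty]$, let $u=Sf$ be the horizontally periodic solution of
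\begin{equation}\label{eq:stokes}
-\Delta u+\delta^{-2}e_3\times u+\nabla p=f,\qquad\dv u=0,\qquad u|_{z=0,1}=0,
\end{equation}
given by the Lax--Milgram lemma. The number $\delta$ is the thickness of the Ekman layer. We write $w=u_3$ and $\zeta=\partial_1u_2-\partial_2u_1$.

\begin{lemma}\label{lem:basic}
We have $\|\nabla S\dv F\|\le\|F\|$. If $u=Sf$ with $f\in L^2$, then
$$
\|\nabla w_z\|+\|\nabla\zeta\|\lesssim\|f\|,\qquad\|w_z\|\lesssim\min\{\delta,1\}\|f\|.
$$
\end{lemma}
\begin{proof}
The Coriolis term is skew and commutes with horizontal derivatives. Testing \eqref{eq:stokes} with $u$ gives the first bound. Testing with $-(\partial_1^2+\partial_2^2)u$, as in \cite{DC}, gives the second one, because $w_z=-\partial_1u_1-\partial_2u_2$. Next, multiply the equation $-\Delta\zeta-\delta^{-2}w_z=\partial_1f_2-\partial_2f_1$ by $w_z$, which vanishes on the plates. This gives $\delta^{-2}\|w_z\|^2\lesssim\|f\|^2$. For $\delta\geq1$ use the Poincar\'e inequality instead.
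\end{proof}

Let now $f=\beta e_3$. Then $\av u=0$. For a horizontal wave vector of length $k>0$, the Fourier coefficients of $w,\zeta,\beta$, denoted by the same letters, satisfy
\begin{equation}\label{eq:mode}
\Delta_k^2w-\delta^{-2}\zeta'=k^2\beta,\qquad\Delta_k\zeta+\delta^{-2}w'=0,\qquad\Delta_k=\partial_z^2-k^2 .
\end{equation}
This system has real coefficients, so we may treat its solutions as real. The contribution of the mode to $\av{|\nabla u|^2}$ is
$$
\en=k^{-2}(w''^2+\zeta'^2)+2w'^2+\zeta^2+k^2w^2 .
$$
Besides the \emph{no-slip} conditions $w=w'=\zeta=0$ at $z=0,1$, we use the \emph{stress-free} conditions $w=w''=\zeta'=0$, under which \eqref{eq:mode} is solved by sine and cosine series. The system is invariant under $z\mapsto1-z$, $\zeta\mapsto-\zeta$, so each estimate at the lower plate has a counterpart at the upper one.

Integrating the second equation in \eqref{eq:mode} we get
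\begin{equation}\label{eq:int}
\delta^{-2}w=\zeta'(0)-\zeta'+k^2\Psi,\qquad\Psi(z)=\int_0^z\zeta .
\end{equation}
Put $\sigma=\min\{\delta,1/k\}$. In the no-slip case with $\delta\le1$ we have $w^2+\Psi^2\le\sigma^3\int_0^\sigma(w''^2+\zeta'^2)$ on $(0,\sigma)$. Averaging \eqref{eq:int} over this interval gives
\begin{equation}\label{eq:stress}
\zeta'(0)^2\lesssim\frac{k^2}\sigma\int_0^\sigma\en .
\end{equation}

\begin{lemma}\label{lem:coercive}
There is a universal $C_0\ge4$ with the following property. Let $C_0\delta\le\rho\le1$ and $\phi=(z+\rho)^{-1}$. Let $(w,\zeta)$ solve \eqref{eq:mode}. Suppose that either the boundary conditions are stress-free, or they are no-slip and $\rho\ge C_0/(k^2\delta)$. Then
$$
\frac1\rho\int_0^\rho\en+\frac1{\log^2(2/\rho)}\int\phi\,\en+k^2\int\phi w^2\lesssim\int\phi\beta w .
$$
\end{lemma}
\begin{proof}
For a function $v$ with $v(0)=0$ let $H(v)=\int(z+\rho)|(\phi v)'|^2$. With $y=\phi v$ we have
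\begin{equation}\label{eq:H}
v'=y+(z+\rho)y',\qquad y(z)^2\le H(v)\log(1+z/\rho),\qquad\int v'(\phi v)'=H(v)+\tfrac12y(1)^2 .
\end{equation}
Define
$$
Q=k^{-2}\int\phi\,(w''^2+\zeta'^2+k^4w^2)+H(w)+H(\Psi).
$$
By the first two relations in \eqref{eq:H}, the left side of the assertion is $\lesssim Q$. We will show that $Q\le2\int\phi\beta w$.

Multiply the first equation in \eqref{eq:mode} by $\phi w$. For both sets of boundary conditions
$$
k^2\int\phi\beta w=\int\big(w''(\phi w)''+2k^2w'(\phi w)'+k^4\phi w^2\big)+\delta^{-2}\int\phi\zeta w'+\delta^{-2}\int\phi'\zeta w .
$$
We use the second equation in \eqref{eq:mode} in the second integral on the right, and \eqref{eq:int} in the third. The terms $\phi'\zeta\zeta'$ cancel, and the sum of these two integrals equals
$$
\int\phi\zeta'^2+k^2\int\Psi'(\phi\Psi)'+\zeta'(0)\int\phi'\zeta .
$$
Therefore, by \eqref{eq:H},
\begin{equation}\label{eq:coer}
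k^2\int\phi\beta w\ge k^2Q+\int w''(2\phi'w'+\phi''w)+\zeta'(0)\int\phi'\zeta .
\end{equation}

We claim that $\int\phi^5w^2\lesssim C_0^{-2}k^2Q$. This is clear if $k\rho\ge C_0$, which covers the no-slip case, since there $\rho^2\ge C_0\delta\cdot C_0/(k^2\delta)$. If $k\rho<C_0$, then $\zeta'(0)=0$, and \eqref{eq:int}, \eqref{eq:H} give
$$
\int\phi^5w^2\lesssim\delta^4\int\phi^5(\zeta'^2+k^4\Psi^2)\lesssim(\delta/\rho)^4(1+k^2\rho^2)k^2Q\lesssim C_0^{-2}k^2Q .
$$
An integration by parts now yields
$$
\int\phi^3w'^2\lesssim\Big(\int\phi w''^2\int\phi^5w^2\Big)^{1/2}+\int\phi^5w^2\lesssim C_0^{-1}k^2Q .
$$
So the middle term on the right of \eqref{eq:coer} is $O(C_0^{-1/2}k^2Q)$.

The last term in \eqref{eq:coer} is present only in the no-slip case, where $k^2\sigma\rho\ge C_0$. By \eqref{eq:stress}, $\zeta'(0)^2\lesssim k^2\rho Q/\sigma$, and by \eqref{eq:H}, $|\int\phi'\zeta|\lesssim Q^{1/2}/\rho$. Hence this term is also $O(C_0^{-1/2}k^2Q)$. It remains to choose $C_0$ large.
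\end{proof}

The next lemma estimates the flow needed to remove a slip velocity from the plates.

\begin{lemma}\label{lem:corrector}
Let $\delta\le1/4$, and let $(w,\zeta)$ solve \eqref{eq:mode} with $\beta=0$. Suppose that $w=0$ and $|w'|+|\zeta|\le\alpha$ at $z=0,1$. Then
$$
\int(\zeta'^2+k^2\zeta^2)\lesssim\alpha^2/\sigma,\qquad\sup|w|\lesssim\sigma\alpha .
$$
\end{lemma}
\begin{proof}
Let $D=\int(|\Delta_kw|^2+\zeta'^2+k^2\zeta^2)=k^2\int\en$. Choose $(w_0,\zeta_0)$ with the same boundary values of $w,w',\zeta$, supported within distance $\sigma$ of the endpoints, and such that $|w_0^{(j)}|\lesssim\alpha\sigma^{1-j}$ and $|\zeta_0^{(j)}|\lesssim\alpha\sigma^{-j}$ for $j\le2$. Testing \eqref{eq:mode} with $w-w_0$ and $\zeta-\zeta_0$ gives
$$
D=\int(\Delta_kw\,\Delta_kw_0+\zeta'\zeta_0'+k^2\zeta\zeta_0)+\delta^{-2}\int(\zeta w_0'-w'\zeta_0).
$$
Within distance $\sigma$ of the endpoints we have $|w'|+|\zeta|\lesssim\alpha+(\sigma D)^{1/2}$. Hence $D\lesssim\alpha(D/\sigma)^{1/2}+\alpha^2/\sigma$, that is, $D\lesssim\alpha^2/\sigma$.

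Let $\kappa=k^2\delta^2$. If $\kappa$ is bounded below, then $\sup w^2\lesssim k^{-3}D\lesssim\sigma^2\alpha^2$. So assume that $\kappa$ is small, in which case $\sigma=\delta$. Eliminating $\zeta$ we find $\Delta_k^3w+\delta^{-4}w''=0$. The polynomial $(s-\kappa)^3+s$ has a root $s_0\in(0,\kappa)$ and two roots $s_\pm$ close to $\pm i$. Thus $w=v_0+v_++v_-$, where $\delta^2v_j''=s_jv_j$ and each $v_j$ is a combination of $w,\delta^2w'',\delta^4w''''$ with bounded coefficients.

In the variable $z/\delta$, the pair $(w/\delta,\zeta)$ solves a linear system of ordinary differential equations with bounded constant coefficients. It is $O(\alpha)$ on a unit interval at each end, and hence so are its derivatives. Consequently $|v_j|\lesssim\delta\alpha$ at $z=0,1$. Finally, $\lambda=\sqrt{s_j}/\delta$ satisfies $\operatorname{Re}\lambda\ge|\lambda|/2$, so $|\sinh(\lambda z)/\sinh\lambda|\lesssim1$ on $[0,1]$. Therefore $\sup|v_j|\lesssim\delta\alpha$.
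\end{proof}

We can now bound the vertical velocity near a plate for all rotation rates at once.

\begin{proposition}\label{prop:wall}
There is a universal $C_1$ with the following property. Let $0<h\le1/8$, $\delta\in(0,\infty]$, and
$$
\rho=\min\{1,\max\{h,C_0\delta\}\},\qquad\phi_\rho=\frac1{z+\rho}+\frac1{1-z+\rho}.
$$
Let $u=S(\beta e_3)$ with $|\beta|\le R$. Then
$$
\mathcal Q:=\int\phi_\rho\av{\beta w}+C_1(R\rho\log h)^2\ge(R\rho\log h)^2\qquad\text{and}\qquad\sup_{z\le h}\av{w^2}\lesssim h^4\rho^{-2}\mathcal Q .
$$
\end{proposition}
\begin{proof}
\textbf{Step 1.} \emph{Estimates at the scale $\rho$.} We prove the lower bound for $\mathcal Q$ together with
\begin{equation}\label{eq:scale}
\sup_{z\le\rho}\av{w^2}\lesssim\rho^2\mathcal Q,\qquad\text{and}\qquad\int_0^\rho\av{\zeta^2}\lesssim\rho\,\mathcal Q\quad\text{if }\rho\le C_0\delta .
\end{equation}
For $\rho=1$ all this follows from $\|\nabla u\|\lesssim R$. Let $\rho<1$, so that $C_0\delta\le\rho$.

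In each mode write $(w,\zeta)=(w^s,\zeta^s)+(w^c,\zeta^c)$, where $(w^s,\zeta^s)$ is the stress-free solution with the same $\beta$. Put $I_k=\int\phi_\rho\beta w^s$. By Lemma \ref{lem:coercive}, the integrals of its density $\en$ over $(0,\rho)$ and $(1-\rho,1)$ are $\lesssim\rho I_k$. In particular $|w^s|^2\lesssim\rho^2I_k$ on $(0,\rho)$. By the trace inequality, Lemma \ref{lem:corrector} applies to $(w^c,\zeta^c)$ with $\alpha^2\lesssim(1+k\rho)I_k$. Hence $\sigma\alpha^2\lesssim\rho I_k$ and
$$
\sup_{[0,1]}|w^c|^2\lesssim\rho^2I_k .
$$
If $\rho=C_0\delta$, the same lemma gives $\int_0^\rho|\zeta^c|^2\lesssim\sigma\alpha^2\lesssim\rho I_k$. Here we use its bound for $\zeta'$ when $k\delta\le1$, and its bound for $k\zeta$ otherwise.

Summing over the modes we get \eqref{eq:scale} with $I=\sum I_k\ge0$ in place of $\mathcal Q$. Moreover,
$$
I=\int\phi_\rho\av{\beta w}-\int\phi_\rho\av{\beta w^c}\le\int\phi_\rho\av{\beta w}+CR\rho|\log h|\,I^{1/2}.
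$$
So $I/2+(R\rho\log h)^2\le\mathcal Q$ if $C_1$ is large.

\textbf{Step 2.} \emph{From $\rho$ to $h$.} If $\rho\le4h$ we are done. Otherwise $\rho\le C_0\delta$. Put
$$
N_r(u)^2=r^{-5}\int_0^r\av{w^2}+r^{-3}\int_0^r\av{\zeta^2}.
$$
Suppose that the force vanishes for $z<r$, where $r\le\rho$. In this region $\Delta^2w=\delta^{-2}\zeta_z$ and $\Delta\zeta=-\delta^{-2}w_z$, with Dirichlet conditions at $z=0$. After rescaling by $r$, the coefficients of the lower order terms are at most $C_0^2$. Local elliptic estimates \cite{ADN} on cubes of side $r$, averaged over horizontal translations, give $\av{w_{zz}^2}\lesssim N_r(u)^2$ for $z\le r/2$. Thus
\begin{equation}\label{eq:local}
\sup_{z\le h}\av{w^2}^{1/2}\lesssim h^2N_r(u)\qquad\text{if }r\ge2h .
\end{equation}

Let $r_j=2^{-j}\rho$, and choose $n$ with $2h<r_n\le4h$. Write $u=u^\infty+\sum_{j=0}^nu^j$, where $u^\infty$ is generated by the part of $\beta$ in $z>\rho$, $u^j$ for $j<n$ by the part in $r_{j+1}<z<r_j$, and $u^n$ by the part in $z<r_n$. By Lemma \ref{lem:basic},
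$$
\|w^j_{zz}\|+\|\zeta^j_z\|\lesssim Rr_j^{1/2},\qquad\text{so that}\qquad N_r(u^j)\lesssim R(r_j/r)^{1/2}.
$$
Each $u^j$ therefore contributes $O(Rh^2)$ to $\av{w^2}^{1/2}$ on $z\le h$. This follows from \eqref{eq:local} with $r=r_{j+1}$ if $j<n$, and from the bound for $w^n_{zz}$ if $j=n$. By \eqref{eq:scale}, $N_\rho(u^\infty)\lesssim\mathcal Q^{1/2}/\rho+R$, and \eqref{eq:local} applies to $u^\infty$ with $r=\rho$. Since $(n+1)R\lesssim R|\log h|\le\mathcal Q^{1/2}/\rho$, the assertion follows.
\end{proof}

\section{Problem formulation, scalings and preliminaries}\label{sec:form}

\noindent\textbf{Scalings.} The units and the numbers $\Ra,\Pra,K,L,M,G$ are those of \cite{KL}. A layer of depth $h_0$ and viscosity $\nu$, rotating with angular velocity $\Omega_0e_3$, has $E=\nu/(2\Omega_0h_0^2)$. The centrifugal force is absorbed in the pressure. The term with $e_3\times\gamma$ in \eqref{eq:g} arises when the time derivative of the spin is written in the rotating frame, and we use only its skew symmetry. Terms with $1/\Pra$ or $1/E$ are omitted when the parameter is infinite. From now on
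$$
\delta=((1+K)E)^{1/2}.
$$
After division by $1+K$, equation \eqref{eq:u} takes the form \eqref{eq:stokes} with the force
\begin{equation}\label{eq:force}
RTe_3+\frac1{1+K}\Big(2K\rot\gamma-\frac1\Pra\big(u_t+\dv(u\otimes u)\big)\Big).
\end{equation}

\noindent\textbf{Weak solutions.} We need only the following properties.

\begin{definition}\label{def:weak}
A weak solution is a triple $u,\gamma,T\in L^2_{loc}([0,\infty);H^1)$ which satisfies \eqref{eq:bc}, solves \eqref{eq:u}--\eqref{eq:T} in the sense of distributions, has $0\le T\le1$, and obeys the energy inequality in the form
$$
\sup_{t>0}\int_0^t\Big(\|\nabla u\|^2+L\|\nabla\gamma\|^2-\Ra\int\av{u_3T}\Big)dt'<\infty .
$$
Its Nusselt number is
$$
\Nus=1+\limsup_{t\to\infty}\frac1t\int_0^t\int\av{u_3T}\,dz\,dt'.
$$
\end{definition}

The Galerkin solutions of \cite{KL} have these properties when the initial temperature lies in $[0,1]$, and so do all trajectories on the attractor constructed there. The rotation terms do no work, so they do not affect the Galerkin construction.

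By the energy inequality, $1\le\Nus<\infty$. Fix times $t_n\to\infty$ along which the upper limit is attained, and write $[g]=\limsup_nt_n^{-1}\int_0^{t_n}g\,dt$. Since $T$ is bounded, $T_t\in L^2_{loc}(H^{-1})$, and we may test \eqref{eq:T} with $T-1+z$. Together with the energy inequality this gives
\begin{equation}\label{eq:diss}
[\|\nabla u\|^2+L\|\nabla\gamma\|^2]\le\Ra\,\Nus,\qquad[\|\nabla T\|^2]\le\Nus ,
\end{equation}
and the same bounds hold along any other sequence of times.

\medskip
\noindent\textbf{Averaging over short times.} To treat the time derivative in \eqref{eq:force} as a force, we put
$$
h=(R\Lambda)^{-1/3},\qquad t_*=(\Lambda\Ra)^{-1},\qquad\tilde g(t)=\frac1{t_*}\int_t^{t+t_*}g .
$$
This averaging hardly changes the heat flux. Here and in Section \ref{sec:upper} the constants hidden in $\lesssim$ remain universal.

\begin{lemma}\label{lem:flux}
Let $\phi$ be a Lipschitz function with $|\phi|+|\phi'|^{1/2}\le8/(h+\min\{z,1-z\})$. For large $\Ra$ and either sign,
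$$
\Big[\pm\Big(\int\phi\av{\tilde u_3\tilde T}-\Nus\int\phi\Big)\Big]\lesssim\frac1h+\frac\Nus\Lambda .
$$
\end{lemma}
\begin{proof}
Test \eqref{eq:T} with the primitive of $\phi-\int\phi$ which vanishes on both plates. It follows that the averages of $\int\phi\av{u_3T-T_z}$ over $(0,t_n)$ tend to $\Nus\int\phi$. An integration by parts gives $|\int\phi\av{T_z}|\lesssim1/h$. By \eqref{eq:diss}, replacing $u_3T$ with $\widetilde{u_3T}$ changes these averages by $O(t_n^{-1/2})$.

It remains to estimate $\widetilde{u_3T}-\tilde u_3\tilde T$, which is the mean of $u_3(s)(T(s)-T(s'))$ over $s,s'\in(t,t+t_*)$. Test \eqref{eq:T} between $s$ and $s'$ with the fixed function $\phi u_3(s)$. By $|T|\le1$ and the Hardy inequality,
$$
\Big|\int\phi\av{u_3(s)(T(s)-T(s'))}\Big|\lesssim\|\nabla u(s)\|\int_t^{t+t_*}\big(\|\nabla u\|+h^{-1}\|\nabla T\|\big).
$$
By \eqref{eq:diss}, the long time average of this error is $\lesssim t_*(\Ra+\Ra^{1/2}/h)\Nus\lesssim\Nus/\Lambda$.
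\end{proof}

\section{Upper bound on the Nusselt number}\label{sec:upper}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
By $C_*$ we denote constants which may depend on the fixed parameters. Replacing the periods by suitable multiples, we may assume that they lie in $[L_*/2,L_*]$, so that $\|u\otimes u\|\le C_*\|\nabla u\|^2$. Average the momentum equation over $(t,t+t_*)$. By \eqref{eq:force}, for almost every $t$,
$$
\tilde u=U+Sf+S\dv F,\qquad U=S(R\tilde Te_3),
$$
where
$$
f=\frac1{1+K}\Big(2K\rot\tilde\gamma-\frac{u(t+t_*)-u(t)}{t_*\Pra}\Big),\qquad F=-\frac{\widetilde{u\otimes u}}{(1+K)\Pra}.
$$
From (H) and \eqref{eq:diss} we obtain
\begin{equation}\label{eq:fF}
[\|f\|]\le C_*\Lambda(R\,\Nus)^{1/2},\qquad[\|F\|]\le C_*\Nus .
\end{equation}

Let $\rho$ and $\mathcal Q(t)$ be given by Proposition \ref{prop:wall} for $\beta=R\tilde T(t)$. By the Hardy inequality and Lemma \ref{lem:basic},
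$$
\int\phi_\rho\av{|\tilde u_3-U_3|}\lesssim\|\partial_z(\tilde u_3-U_3)\|\lesssim\rho\|f\|+\|F\|.
$$
Lemma \ref{lem:flux} with $\phi=\phi_\rho$ now gives
$$
[\mathcal Q]\lesssim R\Lambda\Nus+\frac Rh+(R\rho\Lambda)^2+C_*\Lambda^{-1/2}(R\rho\Lambda)(R\Lambda\Nus)^{1/2}+C_*R\,\Nus .
$$
For large $\Ra$ the last two terms are dominated by the others. Since $R\Lambda=h^{-3}$ and $\rho\ge h$, Proposition \ref{prop:wall} yields
$$
\Big[\sup_{z\le h}\av{U_3^2}\Big]\lesssim h^4\rho^{-2}[\mathcal Q]\lesssim\frac\Nus h+\frac1{h^2}.
$$

For $z\le h$, Lemma \ref{lem:basic} gives $\av{|\tilde u_3-U_3|}\lesssim h^{3/2}\|f\|+h^{1/2}\|F\|$. We apply Lemma \ref{lem:flux} with $\phi=2h^{-1}(1-z/h)_+$ and use \eqref{eq:fF} to get
$$
\Nus\lesssim\frac1h+\frac\Nus\Lambda+\Big(\frac\Nus h\Big)^{1/2}+C_*(\Lambda\Nus)^{1/2}+C_*h^{1/2}\Nus .
$$
For large $\Ra$ this implies $\Nus\lesssim1/h=(R\Lambda)^{1/3}$.
\end{proof}

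\section{A priori estimates for steady rolls}\label{sec:apriori}

We consider a family of steady problems with parameters
\begin{equation}\label{eq:range}
0\le s\le1,\qquad0\le B\le R,\qquad R^{-2/5}\le\delta\le(4/R)^{1/3}.
\end{equation}
The Ekman number is $E=\delta^2/(1+K)$. We put
$$
k=(10/\delta^2)^{1/3},\qquad\ell=\frac1{k^2\delta},\qquad a=\Lambda^{-5}\delta^{-2},\qquad d(z)=\ell+\min\{z,1-z\}.
$$
Thus $\delta^4k^6=100$ and $B\le4\delta^{-3}$. Also $\ell$ is a constant multiple of $\delta^{1/3}$, and $\log(1/\delta)$ is comparable to $\Lambda$. From now on the constants in $\lesssim$ and $O(\cdot)$ may depend on the fixed parameters and on the number $\varepsilon$ introduced below. The symbol $o(1)$ refers to $\Ra\to\infty$, uniformly in \eqref{eq:range} and in $\Pra\ge c_0\Ra$.

Write $x=x_1$. Let $\mathcal V$ be the space of divergence-free $H^1$ fields $u(x,z)\in\mathbb R^3$ which have period $2\pi/k$, vanish on the plates, and have $u_1,u_2$ odd and $u_3$ even in $x$. Such fields have $\av u=0$, so $\|u\|\le\|\nabla u\|/k$. Given $u\in\mathcal V$, let $b$ solve
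\begin{equation}\label{eq:b}
u\cdot\nabla b=\Delta b,\qquad b|_{z=0}=B,\qquad b|_{z=1}=0,
\end{equation}
let $\gamma$ be the steady solution of the linear equation \eqref{eq:g} vanishing on the plates, and put
$$
f(u)=(1+K)^{-1}\big(2K\rot\gamma-\Pra^{-1}\dv(u\otimes u)\big).
$$
We look for $(u,\tau)\in\mathcal V\times\mathbb R$ such that
\begin{equation}\label{eq:aux}
u=U+sSf(u),\qquad U=S\Big(\Big(b+\frac{\tau a}{\delta^2k^2}\cos kx\Big)e_3\Big),\qquad\|\nabla u\|=a .
\end{equation}
The linear problems involved are uniquely solvable and are invariant under the half-turn about the vertical axis. Hence $b$ is even in $x$, and $U$ and $Sf(u)$ belong to $\mathcal V$. If $s=1$, $B=R$ and $\tau=0$, then $(u,\gamma,b/R)$ is a steady solution of \eqref{eq:u}--\eqref{eq:bc}.

The term $Sf(u)$ is small. Testing \eqref{eq:g} with $\gamma$ gives $L\|\nabla\gamma\|\le2K\|u\|$, so $\|\nabla S\rot\gamma\|\lesssim a/k^2$. Also
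$$
\|u\otimes u\|^2\le\sup_z\av{|u|^2}\int\sup_x|u|^2\lesssim a^4k^{-3}\lesssim\delta^{-6},
$$
while $\Pra\ge c_0\delta^{-5/2}$. Thus every solution of \eqref{eq:aux} satisfies
\begin{equation}\label{eq:rem}
\|\nabla(u-U)\|\lesssim\delta^{-2/3},\qquad\|u-U\|\lesssim1,\qquad\|\nabla U\|=(1+o(1))a .
\end{equation}

For $n\ge1$, let $w_n,\zeta_n,b_n$ be the coefficients of $\cos nkx$ in $U_3,\partial_xU_2,b$. The pair $(w_n,\zeta_n)$ is a no-slip solution of \eqref{eq:mode} with wavenumber $k_n=nk$ and force $\beta_n$, where $\beta_1=b_1+\tau ka/10$ and $\beta_n=b_n$ for $n\ge2$. The corresponding densities satisfy $\sum\en_n=2\av{|\nabla U|^2}$. The quantity which we follow is
$$
W=\frac{w_1+\delta^2\zeta_1'}{\delta^2k^2a},\qquad\text{for which}\qquad W'=\frac{\zeta_1}a .
$$
It is the normalized first harmonic of the vertical velocity with its Ekman layers removed. Given $\varepsilon>0$, we call a solution of \eqref{eq:aux} \emph{admissible} if $\tau\ge0$ and $W\ge\varepsilon d$ on $[0,1]$. This section is devoted to the following result.

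\begin{proposition}\label{prop:cone}
There is a universal $\varepsilon>0$ such that, for large $\Ra$:
\begin{itemize}
\item[(i)] every admissible solution satisfies $W\ge2\varepsilon d$, $\tau\lesssim1$ and $B\le3\delta^{-3}$;
\item[(ii)] every solution with $s=B=0$ and $\tau>0$ satisfies $W\ge2\varepsilon d$.
\end{itemize}
\end{proposition}

\subsection{Maximum principle for temperature}
Since $u\in L^p$ for all finite $p$, the solution of \eqref{eq:b} lies in $W^{2,p}$ and is $C^1$ up to the boundary. We have $0\le b\le B$, so $b_z\le0$ on the plates. The flux $J=\av{u_3b-b_z}$ does not depend on $z$. Hence
$$
J\ge0,\qquad J=B+\int\av{u_3b}.
$$
Let $\bar b=\av b$ and $\theta=b-\bar b$. Let $b^+(z)$ and $b^-(z)$ be the maximum and the minimum of $b(\cdot,z)$, and $\omega=b^+-b^-$. The profile $\bar b$ need not be monotone, so we introduce
$$
b^*(z)=\max_{z'\ge z}\bar b(z'),\qquad q=-\delta^4k^2(b^*)'\ge0 .
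$$
The function $b^*$ is Lipschitz and equals $\bar b$ at $z=0,1$.

\begin{lemma}\label{lem:max}
We have $0\le b^*-\bar b\le\omega\le\pi k^{-1}\av{b_x^2}^{1/2}$ and $\|\nabla b\|^2=JB$. For $0<z<1/2$,
\begin{equation}\label{eq:slab}
\int_z^{1-z}\av{|\nabla b|^2}\le J\Big(\frac1{\delta^4k^2}\int_z^{1-z}q+\omega(z)+\omega(1-z)\Big).
\end{equation}
\end{lemma}
\begin{proof}
By the maximum principle, $b\le b^+(z)$ above the level $z$ and $b\ge b^-(z)$ below it. In particular $b^-\le\bar b\le b^*\le b^+$. The bound for $\omega$ follows by integrating $b_x$ over a period.

For $0\le c_1\le c_2\le B$, multiply \eqref{eq:b} by $\min\{c_2,\max\{b,c_1\}\}$. The advection term integrates to zero, and we obtain
$$
\int\av{|\nabla b|^2\,\mathbf 1_{\{c_1<b<c_2\}}}=J(c_2-c_1).
$$
The choice $(c_1,c_2)=(0,B)$ gives $\|\nabla b\|^2=JB$. The choice $(b^-(1-z),b^+(z))$ gives \eqref{eq:slab}, since between the levels $z$ and $1-z$ the values of $b$ lie in $[c_1,c_2]$.
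\end{proof}

\subsection{Energy estimates}
We define
$$
X=\|d^{-1/2}\nabla U\|,\quad Y=\delta^2k\|d^{1/2}\nabla b\|,\quad Z=\delta^2k\int\av{|\nabla b|^2}^{1/2},\quad\Theta=1+\frac1\Lambda\int q\,d(z)\,dz .
$$
Note that
\begin{equation}\label{eq:Z}
\delta^2k^2\int(|b_1|+\omega)\lesssim Z\lesssim\Lambda^{1/2}Y .
\end{equation}

\begin{lemma}\label{lem:energy}
Every admissible solution satisfies
\begin{equation}\label{eq:balance}
\frac J{a^2}+\frac\tau2\int W=1+o(1).
\end{equation}
In particular $J\le(1+o(1))a^2$ and $\tau\lesssim1$. Moreover,
\begin{equation}\label{eq:XYZ}
X\lesssim\Lambda^{3/2}a,\qquad Y\lesssim(\Lambda\Theta)^{1/2}a,\qquad Z\lesssim\Lambda\Theta^{1/2}a .
\end{equation}
\end{lemma}
\begin{proof}
As $\zeta_1$ vanishes on the plates, $\int w_1=\delta^2k^2a\int W$. The energy identity for $U$ therefore reads $\|\nabla U\|^2=\int\av{U_3b}+\frac12\tau a^2\int W$. By \eqref{eq:rem}, $\int\av{U_3b}=J+O(B)$. Since $B=o(a^2)$, this proves \eqref{eq:balance}.

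Let $\phi=(z+C_0\ell)^{-1}$ and $I=\sum_n\int\phi\beta_nw_n$. The no-slip case of Lemma \ref{lem:coercive} applies to all modes with $\rho=C_0\ell$. It gives $\int\phi\av{|\nabla U|^2}\lesssim\Lambda^2I$ and $k^2\int\phi w_1^2\lesssim I$. On the other hand, by \eqref{eq:rem} and the Hardy inequality,
\begin{align*}
\frac I2&=\int\phi\,(J+\bar b')+\int\phi\av{(U_3-u_3)b}+\frac{\tau ka}{20}\int\phi w_1\\
&\lesssim\Lambda a^2+B/\ell+B\delta^{-2/3}+a(\Lambda I)^{1/2}.
\end{align*}
The two terms containing $B$ are $o(a^2)$, so $I\lesssim\Lambda a^2$. Together with the same estimate at the upper plate this bounds $X$.

Finally, integrate \eqref{eq:slab} over $z\in(0,1/2)$ and add $\ell\|\nabla b\|^2=\ell JB$. In view of \eqref{eq:Z},
$$
Y^2\lesssim J(\Lambda\Theta+\delta^2Z)\lesssim\Lambda\Theta a^2+\Lambda^{-9/2}aY .
$$
This gives the bounds for $Y$ and $Z$.
\end{proof}

\subsection{The first harmonic of the velocity}
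For $v,\chi\in H^1(0,1)$ let
$$
\fa(v,\chi)=\int(v'\chi'+100\,v\chi)+\frac{\sqrt2}\ell\big(v(0)\chi(0)+v(1)\chi(1)\big).
$$
The boundary terms express the classical law of Ekman pumping, which the next lemma justifies in our setting.

\begin{lemma}\label{lem:ekman}
Consider a solution of \eqref{eq:aux} with $\tau\ge0$ and $J\le2a^2$. Then
\begin{equation}\label{eq:lip}
|W|/d+|W'|\lesssim1+\tau+Z/a .
\end{equation}
If $\chi$ is Lipschitz and $|\chi|+d|\chi'|\le1$, then
\begin{equation}\label{eq:slow}
\fa(W,\chi)=\int\Big(\frac{\delta^2k^2}ab_1+\tau\Big)\chi+O\big(\delta^{1/4}(1+\tau)\big).
\end{equation}
\end{lemma}
\begin{proof}
Put $V=\zeta_1-\delta^2(w_1'''-2k^2w_1')$ and $y=\zeta_1+iw_1'$. By \eqref{eq:mode},
\begin{align}
&V'=\delta^2k^4w_1-\delta^2k^2b_1-\tau a,\label{eq:V}\\
&\delta^2y''-iy=-iV+k^2\delta^2(\zeta_1+2iw_1'),\qquad y(0)=y(1)=0 .\label{eq:y}
\end{align}
The integral of $V$ against a fixed test function with compact support in $(0,1)$ is $O(a)$, as one sees by moving the derivatives from $w_1$ to that function. Also $\|w_1\|\lesssim a/k$ and $\|b_1\|\lesssim(JB)^{1/2}/k\lesssim a\delta^{-3/2}/k$. Hence \eqref{eq:V} and \eqref{eq:Z} give
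\begin{equation}\label{eq:Vb}
\sup|V|\lesssim(1+\tau)a+Z,\qquad\sup|V|+\|V'\|\lesssim A:=(1+\tau)a\delta^{-1/6}.
\end{equation}

The Green function of $\delta^2\partial_z^2-i$ decays exponentially on the scale $\delta$, so that
\begin{equation}\label{eq:ode}
\sup(|v|+\delta|v'|)\lesssim\sup|\delta^2v''-iv|+|v(0)|+|v(1)|.
\end{equation}
As $k^2\delta^2\lesssim\delta^{2/3}$, equation \eqref{eq:y} yields $|y|+\delta|y'|\lesssim\sup|V|$. This proves \eqref{eq:lip}, because $W'=\zeta_1/a$, and $W=\ell\delta\zeta_1'/a$ at the endpoints.

Let $\lambda=e^{i\pi/4}$. Extend $V$ by constants to the real line, and let $\hat V$ be its convolution with $\frac\lambda{2\delta}e^{-\lambda|z|/\delta}$. Then $\delta^2\hat V''-i\hat V=-iV$ and $|\hat V-V|+\delta|\hat V'|\lesssim\delta^{1/2}A$. By \eqref{eq:ode},
$$
y=\hat V-V(0)e^{-\lambda z/\delta}-V(1)e^{-\lambda(1-z)/\delta}+v,\qquad|v|+\delta|v'|\lesssim\delta^{1/2}A .
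$$
Take the real part of this identity, and of its derivative at the endpoints. Since $\delta/\ell\lesssim\delta^{2/3}$, we obtain
$$
\int\frac{|\zeta_1-V|}d+\Big|V(0)-\frac{\sqrt2a}\ell W(0)\Big|+\Big|V(1)+\frac{\sqrt2a}\ell W(1)\Big|\lesssim\Lambda\delta^{1/2}A\lesssim\delta^{1/4}(1+\tau)a .
$$
Now write
$$
a\int W'\chi'=\int(\zeta_1-V)\chi'+V(1)\chi(1)-V(0)\chi(0)-\int V'\chi
$$
and insert \eqref{eq:V}. We have $\delta^2k^4w_1=100aW-100\zeta_1'/k^2$ and $\|\zeta_1'\|/k^2\lesssim a/k$. This gives \eqref{eq:slow}.
\end{proof}

\subsection{The first harmonic of the temperature}
The next lemma shows that, to leading order, the higher harmonics act on the first one only through the mean temperature. It does not require them to be smaller than the first one.

\begin{lemma}\label{lem:temp}
Consider an admissible solution, and let $\chi\in C^3([0,1])$ satisfy
\begin{equation}\label{eq:chi}
|\chi|+d|\chi'|+\Lambda^{-3/2}d^2|\chi''|+\Lambda^{-3}d^3|\chi'''|\le1 .
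\end{equation}
Then
\begin{equation}\label{eq:SL}
\fa(W,\chi)=\int(qW+\tau)\chi+O(\Lambda^{-1/2}\Theta).
\end{equation}
\end{lemma}
\begin{proof}
Since $\delta^2a=\Lambda^{-5}$, by \eqref{eq:slow} it suffices to prove that
\begin{equation}\label{eq:goal}
k^2\int b_1\chi=\frac a{\delta^2}\int qW\chi+O(\Lambda^{9/2}\Theta a^2).
\end{equation}
Multiply \eqref{eq:b} by $2\chi\cos kx$ and use $U\cdot\nabla b=U_3\bar b'+\dv(U\theta)$. This gives
\begin{align*}
k^2\int b_1\chi={}&\Big(\int b_1''\chi-2\int\chi\av{(u-U)\cdot\nabla b\,\cos kx}\Big)-\int\chi w_1\bar b'\\
&-2k\int\chi\av{U_1\theta\sin kx}+2\int\chi'\av{U_3\theta\cos kx}=:I_1+I_2+I_3+I_4 .
\end{align*}

\textbf{Step 1.} \emph{Conduction and the remainder.} On the plates $b_z$ has one sign, so $|b_1'|\le2J$ there. Using \eqref{eq:rem} and $\|\nabla b\|\lesssim a\delta^{-3/2}$ we get
$$
|I_1|\lesssim J+\ell^{-1/2}\|\nabla b\|\lesssim a^2 .
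$$

\textbf{Step 2.} \emph{The mean gradient.} Substitute $w_1=\delta^2k^2aW-\delta^2\zeta_1'$ and $\bar b=b^*-(b^*-\bar b)$. Then
$$
I_2=\frac a{\delta^2}\int qW\chi-\delta^2k^2a\int(\chi W)'(b^*-\bar b)+\delta^2\int\chi\zeta_1'\bar b' .
$$
By Lemma \ref{lem:max}, \eqref{eq:Z} and \eqref{eq:lip}, the second term is $O((a+Z)Z)$. The third one is $O(XY)$, since $|\zeta_1'|\le k\en_1^{1/2}$. By \eqref{eq:XYZ}, both are $O(\Lambda^2\Theta a^2)$.

\textbf{Step 3.} \emph{The horizontal flux.} The second component of \eqref{eq:stokes} reads $U_1=\delta^2\Delta U_2$. As $\theta$ vanishes on the plates,
$$
I_3=2k\delta^2\int\av{\nabla U_2\cdot\nabla(\chi\theta\sin kx)}.
$$
We have $k^2\av{\theta^2}\le\av{\theta_x^2}$ and $|\chi'|\le1/\ell\le k$. Hence $|I_3|\lesssim XY\lesssim\Lambda^2\Theta a^2$.

\textbf{Step 4.} \emph{The vertical flux.} Put $\xi=\chi'$. Only neighbouring harmonics interact in $I_4$:
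$$
I_4=\frac12\sum_{\substack{j,n\ge1\\|j-n|=1}}\int\xi\beta_nw_j-\frac{\tau ka}{20}\int\xi w_2 .
$$
The last term is $O(\Lambda^{1/2}aX)$. In the sum we eliminate $\beta_n$ by means of the momentum equation. The first equation in \eqref{eq:mode} for the mode $n$ and the second one for the mode $j$ give
\begin{equation}\label{eq:cross}
k_n^2\int\xi\beta_nw_j=\int\Big(\Delta_{k_n}w_n\,\Delta_{k_n}(\xi w_j)+(\xi\zeta_n)'\zeta_j'+k_j^2\xi\zeta_n\zeta_j\Big)+\delta^{-2}\int\xi'\zeta_nw_j .
\end{equation}
Here $k_j$ and $k_n$ are comparable. Since $\Lambda^{3/2}\le k\ell$, condition \eqref{eq:chi} gives $|\xi|+|\xi'|/k+|\xi''|/k^2\le1/d$. So the first integral on the right is $O(k_n^2\int(\en_n+\en_j)/d)$.

For the last integral we claim that
\begin{equation}\label{eq:wj}
\int\Big(\frac{w_j}{\delta^2k_j^2}\Big)^2\frac1{d^3}\lesssim\int\frac{\en_j}d .
\end{equation}
By symmetry it suffices to treat $z<1/2$. By \eqref{eq:int}, the expression in parentheses equals $\Psi_j-k_j^{-2}\zeta_j'+k_j^{-2}\zeta_j'(0)$. The Hardy inequality $\int_0^{1/2}\Psi_j^2/d^3\le\int_0^{1/2}\zeta_j^2/d$ handles the first term, and the inequality $k_jd\ge1$ handles the second. By \eqref{eq:stress}, with $\sigma=\min\{\delta,1/k_j\}$, the third one contributes
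$$
\lesssim\frac1{k_j^2\sigma\ell^2}\int_0^\sigma\en_j\le\frac1\ell\int_0^\sigma\en_j .
$$
This proves \eqref{eq:wj}. As $|\xi'|\le\Lambda^{3/2}/d^2$, the last term in \eqref{eq:cross} is $O(k_n^2\Lambda^{3/2}\int(\en_n+\en_j)/d)$.

Dividing by $k_n^2$ and summing, we find $|I_4|\lesssim\Lambda^{3/2}X^2+\Lambda^{1/2}aX\lesssim\Lambda^{9/2}a^2$. This completes the proof of \eqref{eq:goal}.
\end{proof}

\subsection{Positivity of the first harmonic}
The Green function of the form $\fa$ is symmetric, and for $z\le z'$ it equals
$$
g(z,z')=\frac{\varphi(z)\varphi(1-z')}{\varphi(1)+\varphi(0)\varphi'(1)},\qquad\varphi(z)=\frac{\sinh10z}{10}+\frac\ell{\sqrt2}\cosh10z .
$$
Since $\varphi(z)$ is comparable to $z+\ell$, there are universal $c,C>0$ such that
\begin{equation}\label{eq:green}
c\,d(z)d(z')\le g(z,z')\le C\min\{d(z),d(z')\},\qquad|\partial_zg(z,z')|\le C\,\frac{g(z,z')}{d(z)} .
\end{equation}

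\begin{proof}[Proof of Proposition \ref{prop:cone}]
Let $\varepsilon>0$ be arbitrary for now, and consider an admissible solution. The bound for $\tau$ is contained in Lemma \ref{lem:energy}. Put
$$
P(z)=\int g(z,z')(qW+\tau)(z')\,dz'\ge0 .
$$

\textbf{Step 1.} \emph{$W$ is close to $P$.} Fix $z_0\in[0,1]$ and let $r=\Lambda^{-3/2}d(z_0)$. Choose a smooth probability density $m$, supported in $(0,1)\cap(z_0-r,z_0+r)$, with $|m|+r|m'|\lesssim1/r$. Let $\chi=\int g(\cdot,z')m(z')\,dz'$. By \eqref{eq:green} and the equation $\chi''=100\chi-m$, a fixed multiple of $\chi/d(z_0)$ satisfies \eqref{eq:chi}. So \eqref{eq:SL} reads
$$
\int Wm=\int Pm+O(\Lambda^{-1/2}\Theta)\,d(z_0).
$$
By \eqref{eq:lip} and \eqref{eq:XYZ}, the left side is $W(z_0)+O(\Lambda^{-1/2}\Theta)d(z_0)$. By \eqref{eq:green} we have $|P'|\lesssim P/d$, so $\int Pm=(1+O(\Lambda^{-3/2}))P(z_0)$. Since $W\ge\varepsilon d$, we conclude that
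\begin{equation}\label{eq:WP}
|P/W-1|\lesssim\Lambda^{-1/2}\Theta\qquad\text{on }[0,1].
\end{equation}

\textbf{Step 2.} \emph{The temperature drop.} We use the classical ground state substitution. If $q\not\equiv0$, then $P>0$ on $[0,1]$. For $\chi\in H^1(0,1)$, the inequality $P'(\chi^2/P)'\le\chi'^2$ gives
$$
\int q\frac WP\chi^2\le\fa(P,\chi^2/P)\le\fa(\chi,\chi).
$$
By \eqref{eq:WP}, therefore, $\int q\chi^2\le(1+C\Lambda^{-1/2}\Theta)\,\fa(\chi,\chi)$, which is also true for $q\equiv0$. For $\chi=d^{1/2}$ we have $\fa(\chi,\chi)\lesssim\Lambda$, so $\Theta\lesssim1+\Lambda^{-1/2}\Theta$. Hence $\Theta\lesssim1$, and
\begin{equation}\label{eq:marginal}
W=(1+o(1))P,\qquad\int q\chi^2\le(1+o(1))\,\fa(\chi,\chi).
\end{equation}
The choice $\chi=1$ gives $\delta^4k^2B\le(1+o(1))(100+2\sqrt2\,k^2\delta)$. As $k^2\delta\to\infty$, this proves that $B\le3\delta^{-3}$.

\textbf{Step 3.} \emph{The first harmonic is not small.} We show that $\max P$ is bounded below by a universal positive constant.

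Suppose first that $J<a^2/2$. By \eqref{eq:rem}, $\int W=\frac k{10a}\int w_1\le\frac12$. So \eqref{eq:balance} gives $\tau\ge1$, and the claim follows from \eqref{eq:green}.

Now suppose that $J\ge a^2/2$, and let $I=(\frac1{10},\frac9{10})$. In \eqref{eq:marginal} take the piecewise linear $\chi$ which vanishes at $0$ and $1$ and equals one on $[\frac1{20},\frac{19}{20}]$. It has $\fa(\chi,\chi)\le140$. Average \eqref{eq:slab} over $z\in(\frac1{20},\frac1{10})$ and use \eqref{eq:Z}. Since $\delta^2Z=o(1)$ and $\delta^4k^6=100$,
$$
\int_I\av{|\nabla b|^2}\le J\,\frac{140+o(1)}{\delta^4k^2}\le\tfrac32a^2k^4 .
$$
Consequently the higher harmonics can carry only a limited flux through $I$:
$$
\frac12\sum_{n\ge2}\int_Iw_nb_n\le\frac{\|\partial_xU_3\|}{4k^2}\Big(\int_I\av{b_x^2}\Big)^{1/2}\le0.31\,a^2 .
$$
The total is $\int_I\av{U_3b}=0.8J+O(B)\ge(0.4-o(1))a^2$. Hence $\int_Iw_1b_1\ge a^2/6$. As $\int_Ib_1^2\le3a^2k^2$, we get $\|w_1\|\ge a/(11k)$. But $w_1=10aW/k-\delta^2\zeta_1'$, and $\delta^2\|\zeta_1'\|\lesssim\delta^2ka=o(a/k)$. So $\max W\ge1/200$, and the claim follows from \eqref{eq:marginal}.

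By \eqref{eq:green}, $P\ge(c/C)\,d\max P$. Thus $W\ge c_*d$ for large $\Ra$, with a universal $c_*>0$ which does not depend on $\varepsilon$. This proves (i) for any fixed $\varepsilon\le c_*/2$.

\textbf{Step 4.} \emph{Proof of} (ii). Here $b=0$, $J=0$ and $u=U$. The energy identity gives $a=\|\nabla U\|\le\beta_1/k=\tau a/10$, so $\tau\ge10$. We use \eqref{eq:slow} with a fixed multiple of $g(\cdot,z_0)/d(z_0)$ as the test function. This gives
$$
W(z_0)=\tau\int g(\cdot,z_0)+O(\delta^{1/4}\tau)\,d(z_0).
$$
By \eqref{eq:green}, $W/d$ is again bounded below by a universal positive constant. It remains to take $\varepsilon$ small enough.
\end{proof}

\section{Steady rolls, their existence and heat transport}\label{sec:exist}

We use the homotopy invariance of the Leray--Schauder degree \cite{LS} in the following form. Let $\mathcal O$ be a bounded, relatively open subset of $[0,1]\times\mathcal X$, where $\mathcal X$ is a Banach space, and let $\mathcal F:\overline{\mathcal O}\to\mathcal X$ be continuous and compact. If $\mathcal F(\lambda,v)\ne v$ on the relative boundary of $\mathcal O$, then the degree of $\mathrm{Id}-\mathcal F(\lambda,\cdot)$ on the slice $\mathcal O_\lambda$ does not depend on $\lambda$.

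\begin{proof}[Proof of Theorem \ref{thm:lower}]
\textbf{Step 1.} \emph{The homotopy.} We start from $s=B=0$ and $\delta=R^{-2/5}$, and move along a path with three legs. First $s$ increases to $1$, then $B$ increases to $R$, and finally $\delta$ increases to $(4/R)^{1/3}$. We parametrize the path by $\lambda\in[0,1]$, and identify the spaces $\mathcal V$ for different $k$ by the rescaling $(x,u_1)\mapsto(kx,ku_1)$. The solutions of \eqref{eq:aux} are the fixed points of the map
$$
\mathcal F(\lambda,u,\tau)=\big(U+sSf(u),\ \tau+a^2-\|\nabla u\|^2\big)
$$
on $\mathcal V\times\mathbb R$. The energy estimates for the linear problems show that $b,\gamma\in H^1$ and $u\otimes u\in L^2$ depend continuously on $\lambda$ and on $u\in L^4$. Since $\mathcal V$ embeds compactly in $L^4$, the map $\mathcal F$ is continuous and compact on bounded sets. The function $W$ is computed from $U$, so it is defined for all $(\lambda,u,\tau)$. By \eqref{eq:mode} it depends on them continuously in $C([0,1])$. Let
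$$
\mathcal O=\{(\lambda,u,\tau):\ \|\nabla u\|<2a,\ \ 0<\tau<\tau_0,\ \ W>\varepsilon d\text{ on }[0,1]\},
$$
where $\tau_0$ is larger than the bound for $\tau$ in Proposition \ref{prop:cone}.

\textbf{Step 2.} \emph{The degree changes.} For $\lambda=0$, problem \eqref{eq:aux} reads $u=\tau U_0$, $\|\nabla u\|=a$, with a fixed $U_0\ne0$. It has exactly one solution with $\tau>0$, and the linearization at this solution is invertible. By Proposition \ref{prop:cone} the solution lies in $\mathcal O_0$, so the degree is $\pm1$. For $\lambda=1$ we have $B=4\delta^{-3}$. By Proposition \ref{prop:cone}(i) there are no admissible solutions, so the degree is zero.

Hence \eqref{eq:aux} has a solution on the relative boundary of $\mathcal O$. This solution is admissible. It has $\|\nabla u\|=a$, and by Proposition \ref{prop:cone}(i) also $\tau<\tau_0$ and $W\ge2\varepsilon d$. Therefore $\tau=0$, and \eqref{eq:balance} gives $J=(1+o(1))a^2$.

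\textbf{Step 3.} \emph{Conclusion.} For $\tau=0$ the energy identity gives $\|\nabla U\|\le B/k$. By \eqref{eq:rem} this implies $\delta^{-8/3}\lesssim\Lambda^5R$, which is false for $\delta=R^{-2/5}$ and large $\Ra$. So the solution lies on the third leg, where $s=1$ and $B=R$. Thus $(u,\gamma,b/R)$ is a steady solution of \eqref{eq:u}--\eqref{eq:bc} with $E=\delta^2/(1+K)$, and it is smooth by elliptic regularity. By Proposition \ref{prop:cone}(i) we have $\delta^3\le3/R$, so
$$
\Nus=\frac JR=(1+o(1))\frac{\Lambda^{-10}\delta^{-4}}R\ge\frac15R^{1/3}\Lambda^{-10}.
$$
The same inequality for $\delta$ gives the upper bound for $E$. Finally, Theorem \ref{thm:upper} applies to this solution and yields $\delta^{-4}\lesssim R^{4/3}\Lambda^{31/3}$. This gives the lower bound for $E$.
\end{proof}

\begin{remark}
The horizontal periods can be prescribed if one is content with a sequence of Rayleigh numbers. Choose a small $\delta$ for which $2\pi/k$ divides the given period in $x_1$, put $R=4\delta^{-3}$, and follow only the first two legs, at this value of $\delta$. The argument gives a solution with $\tau=0$ and $ka/2\le B\le3\delta^{-3}$, and hence with $s=1$. It is a steady state at the Rayleigh number $(1+K)B$, and its Nusselt number is $J/B\ge cB^{1/3}(\log B)^{-10}$.
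\end{remark}

\begin{thebibliography}{99}

\bibitem{ADN} S. Agmon, A. Douglis, and L. Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math. \textbf{17} (1964), 35--92.

\bibitem{BZ} A.P. Bassom and K. Zhang, \emph{Strongly nonlinear convection cells in a rapidly rotating fluid layer}, Geophys. Astrophys. Fluid Dyn. \textbf{76} (1994), 223--238.

\bibitem{CKLM} M. Caggio, P. Kalita, G. \L{}ukaszewicz, and K.A. Mizerski, \emph{Vertical heat transport at infinite Prandtl number for micropolar fluid}, Arch. Mech. \textbf{72} (2020), 525--553.

\bibitem{CM} S. Chanillo and A. Malchiodi, \emph{Sharp bounds on the Nusselt number in Rayleigh--B\'enard convection and a bilinear estimate via Carleson measures}, arXiv:2001.01662.

\bibitem{CC} G.P. Chini and S.M. Cox, \emph{Large Rayleigh number thermal convection: heat flux predictions and strongly nonlinear solutions}, Phys. Fluids \textbf{21} (2009), 083603.

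\bibitem{CNO} A. Choffrut, C. Nobili, and F. Otto, \emph{Upper bounds on Nusselt number at finite Prandtl number}, J. Differential Equations \textbf{260} (2016), 3860--3880.

\bibitem{CD} P. Constantin and C.R. Doering, \emph{Infinite Prandtl number convection}, J. Stat. Phys. \textbf{94} (1999), 159--172.

\bibitem{CHP} P. Constantin, C. Hallstrom, and V. Poutkaradze, \emph{Logarithmic bounds for infinite Prandtl number rotating convection}, J. Math. Phys. \textbf{42} (2001), 773--783.

\bibitem{DC} C.R. Doering and P. Constantin, \emph{On upper bounds for infinite Prandtl number convection with or without rotation}, J. Math. Phys. \textbf{42} (2001), 784--795.

\bibitem{DOR} C.R. Doering, F. Otto, and M.G. Reznikoff, \emph{Bounds on vertical heat transport for infinite-Prandtl-number Rayleigh--B\'enard convection}, J. Fluid Mech. \textbf{560} (2006), 229--241.

\bibitem{Eringen} A.C. Eringen, \emph{Theory of micropolar fluids}, J. Math. Mech. \textbf{16} (1966), 1--18.

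\bibitem{FP} J. F\"oldes and J.H. Park, \emph{A lower bound on the Nusselt number in stochastically forced Rayleigh--B\'enard convection}, arXiv:2611.32984.

\bibitem{Grooms} I. Grooms, \emph{Asymptotic behavior of heat transport for a class of exact solutions in rotating Rayleigh--B\'enard convection}, arXiv:1403.0658.

\bibitem{Julien} K. Julien, J.M. Aurnou, M.A. Calkins, E. Knobloch, P. Marti, S. Stellmach, and G.M. Vasil, \emph{A nonlinear model for rotationally constrained convection with Ekman pumping}, J. Fluid Mech. \textbf{798} (2016), 50--87.

\bibitem{KLL} P. Kalita, J.A. Langa, and G. \L{}ukaszewicz, \emph{Micropolar meets Newtonian. The Rayleigh--B\'enard problem}, Physica D \textbf{392} (2019), 57--80.

\bibitem{KL} P. Kalita and G. \L{}ukaszewicz, \emph{Micropolar meets Newtonian in 3D. The Rayleigh--B\'enard problem for large Prandtl numbers}, arXiv:1902.07765.

\bibitem{KSA} E.M. King, S. Stellmach, and J.M. Aurnou, \emph{Heat transfer by rapidly rotating Rayleigh--B\'enard convection}, J. Fluid Mech. \textbf{691} (2012), 568--582.

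\bibitem{LS} J. Leray and J. Schauder, \emph{Topologie et \'equations fonctionnelles}, Ann. Sci. \'Ecole Norm. Sup. \textbf{51} (1934), 45--78.

\bibitem{Malkus} W.V.R. Malkus, \emph{The heat transport and spectrum of thermal turbulence}, Proc. Roy. Soc. London A \textbf{225} (1954), 196--212.

\bibitem{OS} F. Otto and C. Seis, \emph{Rayleigh--B\'enard convection: improved bounds on the Nusselt number}, J. Math. Phys. \textbf{52} (2011), 083702.

\bibitem{Tilgner} A. Tilgner, \emph{Bounds for rotating Rayleigh--B\'enard convection at large Prandtl number}, J. Fluid Mech. \textbf{930} (2022), A33.

\bibitem{Wang} X. Wang, \emph{Bound on vertical heat transport at large Prandtl number}, Physica D \textbf{237} (2008), 854--858.

\bibitem{Wen2} B. Wen, D. Goluskin, and C.R. Doering, \emph{Steady Rayleigh--B\'enard convection between no-slip boundaries}, J. Fluid Mech. \textbf{933} (2022), R4.

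\bibitem{Wen1} B. Wen, D. Goluskin, M. LeDuc, G.P. Chini, and C.R. Doering, \emph{Steady Rayleigh--B\'enard convection between stress-free boundaries}, J. Fluid Mech. \textbf{905} (2020), R4.

\bibitem{Yan} X. Yan, \emph{On limits to convective heat transport at infinite Prandtl number with or without rotation}, J. Math. Phys. \textbf{45} (2004), 2718--2743.

\end{thebibliography}
\end{document}
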